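\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tf}{\tilde{f}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Anosov Diffeomorphisms in Hyperbolic Homotopy Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 37D20, 22E25, 20F65}

\begin{abstract}
We prove that an Anosov diffeomorphism of a closed manifold is topologically
conjugate to an affine map of an infranilmanifold if and only if it induces a
hyperbolic automorphism of the fundamental group and the indices of the fixed
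point classes of its iterates grow subexponentially. Both conditions depend
only on the homotopy class. We assume neither transitivity nor any property of
the manifold or of the invariant foliations.
\end{abstract}

\keywords{Anosov diffeomorphism, hyperbolic automorphism, infranilmanifold,
Anosov Lie algebra, fixed point class}

\maketitle

\section{Introduction}\label{introduction}

\subsection{Anosov maps and fundamental groups}
Let $M$ be a closed connected manifold. A diffeomorphism $f$ of $M$ is
\emph{Anosov} if $TM$ is the sum of two invariant subbundles, one uniformly
contracted by $df$ and the other uniformly expanded. We call $f$
\emph{algebraic} if it is topologically conjugate to a hyperbolic affine map of
an infranilmanifold. Algebraic maps come from hyperbolic unimodular automorphisms
of rational nilpotent Lie algebras. The Lie algebras that occur, the Anosov Lie
algebras, were studied by Payne \cite{payne} by means of Galois theory. The
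conjecture behind that study, which goes back to Smale \cite{smale} and Franks
\cite{franks70}, is that every Anosov diffeomorphism is algebraic.

Franks and Manning proved the conjecture when $M$ is an infranilmanifold
(\cite{franks69}, \cite{franks70}, \cite{manning}). Their proof has two halves:
the action of $f$ on $\pi_1(M)$ is hyperbolic, and an Anosov map with hyperbolic
action is algebraic. For an arbitrary manifold, the published criteria place
conditions on the derivative or on the foliations. Brin and Manning assumed that
the spectrum is pinched (\cite{brin}, \cite{brin-manning}). Hammerlindl assumed
that the foliations of the universal cover form a global product, with polynomial
bounds on distances (\cite{hammerlindl}). Nekrashevych, working with Smale
spaces, assumed a global product and a nilpotent deck group
(\cite{nekrashevych}). There are also obstructions for particular manifolds, such
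as those of Gogolev and Lafont \cite{gogolev-lafont} and Zhang \cite{zhang} for
certain aspherical products.

Hyperbolicity makes sense for an automorphism $\varphi$ of any finitely generated
group $\Gamma$. Following Gromov \cite{gromov87} and Bestvina and Feighn
\cite{bestvina-feighn}, we call $\varphi$ \emph{hyperbolic} if there are $m\ge1$
and $\kappa>1$ such that the word length satisfies
\[ \max\{|\varphi^m(\gamma)|,\,|\varphi^{-m}(\gamma)|\}\ge\kappa|\gamma| \]
for all but finitely many $\gamma\in\Gamma$. Many groups that are far from
nilpotent have such automorphisms, among them surface groups and free groups of
rank at least three. One might therefore hope to find a new Anosov diffeomorphism
in a homotopy class resembling that of a pseudo-Anosov map. In this paper we show
that this cannot be done, in any dimension. This extends the second half of the
Franks--Manning theorem to arbitrary manifolds.

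\subsection{Summary of results}
A \emph{fixed point class} of $f^n$ is the projection to $M$ of the fixed point
set of one lift of $f^n$ to the universal cover $\tM$. Let $I_n(f)$ be the
largest absolute value of the index of a fixed point class of $f^n$. The numbers
$I_n(f)$ are homotopy invariants (\cite{jiang}).

\begin{thm}\label{main}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$, and let
$\varphi$ be the induced automorphism of $\pi_1(M)$. The following are
equivalent.
\begin{enumerate}
\item\label{alg} The map $f$ is algebraic.
\item\label{htpy} The automorphism $\varphi$ is hyperbolic, and
$\limsup_n I_n(f)^{1/n}\le1$.
\item\label{proper} The automorphism $\varphi$ is hyperbolic, and the stable
leaves are properly embedded in $\tM$.
\end{enumerate}
\end{thm}

The condition on indices holds, for example, when each iterate of $f$ has at most
one point in each fixed point class. Transitivity of $f$, asphericity of $M$ and
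the global product structure are all conclusions.

Theorem \ref{main} follows from a dichotomy. It uses a property weaker than
hyperbolicity, which we call expansiveness (Definition \ref{chains}).

\begin{thm}\label{dichotomy}
Let $f$ be an Anosov diffeomorphism of a closed connected manifold $M$ that
induces an expansive automorphism of $\pi_1(M)$, and let $\tf$ be a lift of $f$
to $\tM$. Then either $f$ is algebraic, or some stable leaf in $\tM$ contains a
continuum $K$ with more than one point such that
$\sup_{n\ge 0}\diam\tf^{-n}(K)<\infty$. In the second case
$\limsup_n I_n(f)^{1/n}>1$, and some stable leaf is not properly embedded.
\end{thm}

We obtain an obstruction that can be checked on any convenient representative of
a homotopy class. Maps $f$ and $g$ are \emph{homotopy conjugate} if $hf$ is
homotopic to $gh$ for some homotopy equivalence $h$.

\begin{corollary}\label{obstruction}
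Let $g$ be a homeomorphism of a compact connected polyhedron whose fundamental
group is not virtually nilpotent. Suppose that $g$ induces an expansive
automorphism of this group and that $\limsup_nI_n(g)^{1/n}\le1$. Then no Anosov
diffeomorphism is homotopy conjugate to $g$. This applies to every product of one
or more pseudo-Anosov homeomorphisms of closed hyperbolic surfaces, and to the
product of such a map with an algebraic Anosov map.
\end{corollary}

We do not prove the conjecture of Smale and Franks itself. Theorem \ref{main}
shows that it is equivalent to the statement that \eqref{htpy} holds for all
Anosov diffeomorphisms.

The proof has two parts. In the first, expansiveness prevents the holonomy of the
unstable foliation from blowing up. It follows that every pseudo-orbit in $\tM$
with bounded jumps stays near a true orbit. Pseudo-Anosov maps do not have this
property, so it is here that we use the local product structure. In the second
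part, a counting argument shows that a space built from the growth of $\varphi$
is locally compact. The solution of Hilbert's fifth problem then gives an
infinite abelian quotient of a subgroup of finite index. We show that the kernel
is finitely generated, and we repeat.

Several ideas are borrowed. The comparison of orbits at bounded distance in a
cover is due to Franks \cite{franks70} and Handel \cite{handel}. Zhang
\cite{zhang} used Handel's method to exclude transitive Anosov maps from some
homotopy classes on products of two surfaces. The use of Hilbert's fifth problem
is modeled on Gromov's proof of the polynomial growth theorem \cite{gromov81}.
Lemma \ref{unipotent} is related to results on twisted conjugacy of Der\'e
\cite{dere} and of Fel'shtyn and Nasybullov \cite{felshtyn}.

Section \ref{preliminaries} contains definitions and background. The first part
of the proof occupies Section \ref{foliations}. In Section \ref{shadowing} we
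establish elementary properties of automorphisms with shadowing, and in Section
\ref{lengths} we show that they occur only on virtually nilpotent groups. The
results stated above are proved in Section \ref{summary}.

\section{Preliminaries}\label{preliminaries}

\subsection{Expansive automorphisms}

\begin{definition}\label{chains}
Let $\varphi$ be an automorphism of a group $\Gamma$, and let $S$ and $B$ be
finite subsets of $\Gamma$. An \emph{$S$-chain} is a sequence $(g_n)_{n\in\Z}$ in
$\Gamma$ with
\[ g_{n+1}=\varphi(g_n)s_n,\qquad s_n\in S. \]
The $s_n$ are its \emph{jumps}. A \emph{chain} is an $S$-chain for some finite
$S$. Two sequences $(g_n)$ and $(g_n')$ are \emph{$B$-close} if
$g_n^{-1}g_n'\in B$ for all $n$, and \emph{close} if they are $B$-close for some
finite $B$.

The automorphism $\varphi$ is \emph{expansive} if for each finite $S$ there is a
finite set $B(S)$ such that any two close $S$-chains are $B(S)$-close. It has the
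\emph{shadowing property} if there is a finite set $S_0$ such that every chain is
close to an $S_0$-chain.
\end{definition}

The \emph{translate} $(\varphi^n(\gamma)g_n)$ of a chain by $\gamma\in\Gamma$ is
a chain with the same jumps. Expansiveness clearly passes to invariant subgroups
and to finite direct products.

\begin{lemma}\label{hyp-exp}
A hyperbolic automorphism is expansive.
\end{lemma}

\begin{proof}
Let $(g_n)$ and $(g_n')$ be close $S$-chains, let $c_n=g_n^{-1}g_n'$, and choose
$n$ so that $L=|c_n|$ is maximal. Since $c_{j+1}\in S^{-1}\varphi(c_j)S$ for all
$j$, we have $|\varphi^{\pm m}(c_n)|\le L+C$, where $C$ does not depend on the
two $S$-chains. So either $c_n$ is one of the finitely many exceptions, or
$\kappa L\le L+C$.
\end{proof}

\begin{example}\label{pA}
Suppose that the group $\Gamma\rtimes_\varphi\langle t\rangle$, in which
$t\gamma t^{-1}=\varphi(\gamma)$, is word-hyperbolic. Then $\varphi$ is
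expansive. Indeed, an $S$-chain gives a sequence $t^{-n}g_n$ with steps
$t^{-1}s_n$. Counting the exponent of $t$ shows that this is a quasigeodesic,
with constants depending only on $S$. Close chains give quasigeodesics with the
same endpoints, so their Hausdorff distance is bounded in terms of $S$. Counting
the exponent again, the same is true of the distance between the points of equal
index. By Thurston's theorem \cite{thurston}, this applies to the automorphism
induced by a pseudo-Anosov homeomorphism of a closed hyperbolic surface.
\end{example}

\subsection{Anosov diffeomorphisms}
Let $f$ be an Anosov diffeomorphism of $M$. Give $\tM$ a lifted Riemannian metric
$d$, and let $\Gamma$ be the deck group. Fix a point $o\in\tM$ and a lift $\tf$,
and define $\varphi$ by $\tf\gamma=\varphi(\gamma)\tf$. We write $W^s(p)$ and
$W^u(p)$ for the stable and unstable leaves through $p\in\tM$.

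We use the following standard facts (\cite{katok-hasselblatt}). The leaves are
diffeomorphic to Euclidean spaces and vary continuously, and the two foliations
have a local product structure. The map $f$ is expansive in the usual dynamical
sense and satisfies the shadowing lemma, periodic pseudo-orbits being shadowed by
periodic orbits. Every backward orbit tends to one of finitely many basic sets,
and $f$ is transitive on each of them.

An \emph{$r$-pseudo-orbit} of $\tf$ is a sequence $(p_n)_{n\in\Z}$ with
$d(\tf p_n,p_{n+1})\le r$. Here $r$ may be large. If $(g_n)$ is a chain, then
$(g_no)$ is an $r$-pseudo-orbit for some $r$. Conversely, given an
$r$-pseudo-orbit, choose $g_n$ with $d(p_n,g_no)\le\diam M$. Since $\tf$ is
Lipschitz, $(g_n)$ is an $S$-chain with $S$ depending only on $r$. This proves
the next lemma.

\begin{lemma}\label{uniform}
If $\varphi$ is expansive, then for each $r$ there is $C(r)$ such that any two
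$r$-pseudo-orbits with $\sup_nd(p_n,q_n)<\infty$ satisfy
$\sup_nd(p_n,q_n)\le C(r)$.
\end{lemma}

\subsection{Nilpotent groups}\label{nilpotent}
Let $\Gamma$ be finitely generated and virtually nilpotent. It has a
characteristic subgroup of finite index that is a lattice in a simply connected
nilpotent Lie group $N$. An automorphism $\varphi$ of $\Gamma$ induces an
automorphism $\varphi_*$ of the Lie algebra $\mathfrak n$ of $N$.

If $\Gamma$ is torsion-free, then it acts freely and properly discontinuously on
$N$ by affine maps preserving a left-invariant metric, and the quotient is an
infranilmanifold. Moreover there is an affine map $\alpha$ of $N$ with
$\alpha\gamma=\varphi(\gamma)\alpha$ for all $\gamma$ (\cite{lee-raymond}). The
linear part of $\alpha$ has the same eigenvalues as $\varphi_*$. The affine map
$\alpha$ is called hyperbolic if none of these has modulus one. The following two
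lemmas are well known.

\begin{lemma}\label{affine}
Let $\alpha$ be a hyperbolic affine map of $N$. Every $r$-pseudo-orbit of
$\alpha$ is at bounded distance from exactly one orbit, and the distance is
bounded in terms of $r$.
\end{lemma}

\begin{proof}
Let $A$ be the linear part. If the orbits of $x$ and $y$ are at bounded distance,
then $A^n(x^{-1}y)$ is bounded for $n\in\Z$, so $x=y$. For existence, let $Z$ be
the center of $N$. By induction on the dimension, after a bounded modification
the pseudo-orbit $(x_n)$ projects to an orbit in $N/Z$. The errors
$e_n=\alpha(x_n)^{-1}x_{n+1}$ then form a bounded sequence in the vector space
$Z$. Geometric series in the stable and unstable subspaces give a bounded
solution of $z_{n+1}-Az_n=-e_n$, and $(x_nz_n)$ is an orbit. All the bounds
depend only on $r$.
\end{proof}

\begin{lemma}\label{nil-hyp}
If $\varphi_*$ has no eigenvalue of modulus one, then $\varphi$ is hyperbolic.
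\end{lemma}

\begin{proof}
Write $\mathfrak n=V_1\oplus\dots\oplus V_c$, where the $V_i$ are complements
along the lower central series. Let $A_i$ be the diagonal block of $\varphi_*$ on
$V_i$, and put $|X|=\max_i\|X_i\|^{1/i}$. On the lattice in $N$, the word length
of $\gamma$ agrees with $|\log\gamma|$ up to multiplicative and additive
constants (\cite{guivarch}).

Given $K$, choose $m$ so that
$\max\{\|A_i^mv\|,\|A_i^{-m}v\|\}\ge K^i\|v\|$ for all $i$ and $v\in V_i$. As
$X\to\infty$, the $i$th component of $\varphi_*^{\pm m}X$ is
$A_i^{\pm m}X_i+O(|X|^{i-1})$. Taking the $i$ that realizes $|X|$, we get
\[ \max\{|\varphi_*^mX|,|\varphi_*^{-m}X|\}\ge(K-o(1))|X|. \]
For large $K$ this gives the required inequality on the lattice. Passing to its
finitely many cosets changes the lengths by bounded amounts.
\end{proof}

\section{The foliations of the universal cover}\label{foliations}

In this section $f$ is an Anosov diffeomorphism of $M$. We call a subset $K$ of a
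stable leaf in $\tM$ \emph{trapped} if
$\sup_{n\ge0}\diam\tf^{-n}(K)<\infty$. The diameter is measured in $\tM$, not
along the leaf. Paths and continua in a leaf are understood in the topology of
the leaf, and a continuum is \emph{nontrivial} if it has more than one point.

\subsection{Trapped sets}

\begin{lemma}\label{index}
If there is an uncountable trapped set, then there is $N\ge1$ such that
$I_{mN}(f)\ge2^m$ for all $m\ge1$.
\end{lemma}

\begin{proof}
Let $L$ be a Lipschitz constant for $f^{\pm1}$. Let $\epsilon$ be an expansivity
constant for $f$, so small that the projection $\tM\to M$ preserves distances up
to $L\epsilon$. Choose $\delta<\epsilon/4$ so that $4\delta$-pseudo-orbits are
$\epsilon/4$-shadowed.

Let $K$ be uncountable and trapped. There are a basic set $\Lambda$ and an integer
$n_0$ such that uncountably many points of $K$ have projected orbits within
$\delta$ of $\Lambda$ at all times $\le-n_0$. Apply $\tf^{-n_0}$ to these points,
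and keep those in a small neighborhood in the leaf of a condensation point. We
may then assume that $K$ is infinite and trapped, that its backward images
project into the $\delta$-neighborhood of $\Lambda$, and that
$\diam\tf^n(K)<\delta$ for $n\ge0$.

Since $K$ is trapped, there is $J$ such that, for every $n\ge0$, any $J$ points
of $\tf^{-n}(K)$ include two at distance less than $\delta$. Take $J$ distinct
points of $K$. Each pair of them is more than $\epsilon$ apart at some negative
time, and we choose $-n$ earlier than all of these times. Two of the points, say
$p_0$ and $p_1$, are then within $\delta$ of each other at time $-n$ as well as
at time $0$. At the last time when they are more than $\epsilon$ apart, they are
at most $L\epsilon$ apart, so their projections are also more than $\epsilon$
apart.

By transitivity there is a finite $\delta$-pseudo-orbit in $\Lambda$ that begins
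within $\delta$ of the projection of $p_0$ and ends within $\delta$ of the
projection of $\tf^{-n}p_0$. For $a=0,1$, follow the orbit of $p_a$ from time
$-n$ to time $0$ and then follow this pseudo-orbit. We get two closed
$4\delta$-pseudo-orbits $w_0$ and $w_1$ in $M$ of the same length $N$, which can
be concatenated in any order. Each word in $\{0,1\}^m$ thus gives a fixed point
of $f^{mN}$, and different words give different points.

The lifts of $w_0$ and $w_1$ close up by the same deck transformation, because
the two orbit segments are within $\delta$ of each other in $\tM$ at both ends.
Hence the lifts of all $2^m$ concatenations close up by a single deck
transformation $\gamma$. So the $2^m$ points are projections of fixed points of
the one lift $\gamma^{-1}\tf^{mN}$.

The unstable bundle is orientable over $\tM$, and this lift either preserves its
orientation everywhere or reverses it everywhere. Therefore all the points of the
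fixed point class have the same index, $1$ or $-1$.
\end{proof}

\begin{lemma}\label{nonproper}
If there is a nontrivial trapped continuum, then some stable leaf is not properly
embedded in $\tM$.
\end{lemma}

\begin{proof}
Let $K$ be such a continuum. Suitable translates $K_n=\gamma_n\tf^{-n}(K)$ lie in
a fixed compact set $Q$, and their diameters along the leaves tend to infinity.
Passing to a subsequence, choose $p_n\in K_n$ converging to a point $p$. Given
$R$, for large $n$ the connected set $K_n$ contains a point at leaf distance $R$
from $p_n$. By continuity of the leaves, $Q\cap W^s(p)$ contains a point at leaf
distance $R$ from $p$. This holds for every $R$.
\end{proof}

\subsection{Completeness of the holonomy}
Let $c:[0,1]\to W^s(x)$ and $v:[0,1]\to W^u(x)$ be paths starting at $x$. A
\emph{rectangle} spanned by $c$ and $v$ is a continuous map
$R:[0,1]^2\to\tM$ such that $R(\cdot,0)=c$, $R(0,\cdot)=v$, each $R(\cdot,t)$ is
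a path in a stable leaf, and each $R(s,\cdot)$ is a path in an unstable leaf. By
the local product structure a rectangle is unique if it exists, and it depends
continuously on $c$ and $v$.

\begin{proposition}\label{rectangles}
Suppose that $\varphi$ is expansive and that there is no nontrivial trapped
continuum. Then every such pair $c,v$ spans a rectangle.
\end{proposition}

\begin{proof}
Let $t_*$ be the supremum of the $t$ for which the rectangle exists on
$[0,1]\times[0,t]$. We claim that the paths $R(\cdot,t)$, $t<t_*$, are
equicontinuous for the leaf metrics. Granting this, we can cut all of them into
the same number of arcs, each well inside a product box. Moving the arcs one
after another, we can slide each path along $v$ for a time that does not depend
on $t$. It follows that $t_*=1$ and that $R$ exists on the closed square.

For $t<t_*$, the point $R(s,t)$ lies on $W^u(c(s))$ and on $W^s(v(t))$. Its orbit
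is therefore at bounded distance from the sequence
\[ p_n=\tf^nc(s)\quad(n<0),\qquad p_n=\tf^nv(t)\quad(n\ge0). \]
This sequence is an $r$-pseudo-orbit, where $r=\diam c+\diam v$ does not depend
on $s$ or $t$. By Lemma \ref{uniform}, with $C=C(r)$,
\begin{equation}\label{bound}
d(R(s,t),v(t))\le C,\qquad d(\tf^{-n}R(s,t),\tf^{-n}c(s))\le C\quad(n\ge1).
\end{equation}

If the claim fails, there are a small $\epsilon>0$, times $t_j<t_*$ and intervals
$I_j$ with lengths tending to zero such that $K_j=R(I_j,t_j)$ has leaf diameter
exactly $\epsilon$. By \eqref{bound} these sets lie in a compact part of $\tM$. A
subsequence converges in the Hausdorff metric to a nontrivial continuum $K$ in a
local stable leaf. For each fixed $n\ge1$, \eqref{bound} gives
\[ \diam\tf^{-n}(K)\le 2C+\lim_j\diam\tf^{-n}(c(I_j))=2C. \]
So $K$ is trapped, a contradiction.
\end{proof}

\subsection{Global shadowing}

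\begin{proposition}\label{global}
Under the hypotheses of Proposition \ref{rectangles}, the following hold.
\begin{enumerate}
\item There is a homeomorphism $W^s(o)\times W^u(o)\to\tM$ taking the two product
foliations to the stable and unstable foliations.
\item For every $r$, each $r$-pseudo-orbit of $\tf$ is at bounded distance from
exactly one orbit.
\item The automorphism $\varphi$ has the shadowing property.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The argument is classical. Given $a\in W^s(o)$ and $b\in W^u(o)$, join $o$ to
them by paths $c$ and $v$ in the leaves, and let $\Psi(a,b)=R(1,1)$ be the far
corner of the rectangle. The corner does not move when the paths are deformed
with fixed ends, and the leaves are simply connected, so $\Psi$ is well defined.
The map $H=\Psi(\cdot,b)$ is a homeomorphism from $W^s(o)$ to $W^s(b)$, whose
inverse is obtained by sliding back along $v$. In the same way
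$H'=\Psi(a,\cdot)$ is a homeomorphism from $W^u(o)$ to $W^u(a)$.

Let $U$ be a connected open product box containing $\Psi(a,b)$, and let $U^s$ and
$U^u$ be its plaques through that point. Concatenating rectangles shows that
$\Psi$ maps $H^{-1}(U^s)\times H'^{-1}(U^u)$ homeomorphically onto $U$. Thus each
point of $\Psi^{-1}(U)$ lies in an open set mapped homeomorphically onto $U$, and
two such sets are equal or disjoint. So $\Psi$ is a covering map, and hence a
homeomorphism.

(2) Let $(p_n)$ be an $r$-pseudo-orbit. Keep its terms with $|n|\le m$ and
continue them by true orbits in both directions. The resulting $r$-pseudo-orbit
agrees with the orbit of a point $p$ in the distant past and with the orbit of a
point $q$ in the distant future. By (1) there is a point
$z_m\in W^u(p)\cap W^s(q)$. By Lemma \ref{uniform},
$d(\tf^nz_m,p_n)\le C(r)$ for $|n|\le m$. Any limit point of the $z_m$ has an
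orbit within $C(r)$ of $(p_n)$.

For uniqueness, note that by (1) and the compactness of $M$, two points of one
leaf that are at bounded distance in $\tM$ are at bounded distance in the leaf.
Suppose that the orbits of $p$ and $q$ are at bounded distance, and let
$z\in W^s(p)\cap W^u(q)$. The backward orbits of $z$ and $p$ are at bounded
distance in $\tM$, and hence along stable leaves. So $z=p$. In the same way
$z=q$.

(3) Let $S_0$ be a finite set such that every orbit is within $\diam M$ of
$(g_no)$ for some $S_0$-chain $(g_n)$. By (2), every chain is close to one of
these.
\end{proof}

\section{Expansive automorphisms with shadowing}\label{shadowing}

In this section and the next, $\varphi$ is an expansive automorphism of a group
$\Gamma$ that has the shadowing property. We may assume that $S_0$ contains $1$,
and that $B_0=B(S_0)$ is symmetric and contains $1$. Every $S$-chain is
$B(S\cup S_0)$-close to an $S_0$-chain. Reversing a chain gives a chain for
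$\varphi^{-1}$, so $\varphi^{-1}$ has the same two properties.

\subsection{Subgroups and abelian quotients}

\begin{lemma}\label{heredity}
Let $H$ be a $\varphi$-invariant subgroup of $\Gamma$.
\begin{enumerate}
\item If $H$ has finite index, then $\varphi|_H$ has the shadowing property.
\item If $H$ is normal and $\Gamma/H\cong\Z^d$, then the induced matrix $A$ has
no eigenvalue of modulus one, and $\varphi|_H$ has the shadowing property.
\end{enumerate}
\end{lemma}

\begin{proof}
To prove the shadowing property it suffices to find a finite set $T$ such that
every chain in $H$ is close to an $S_0$-chain of the form $(h_nt_n)$, with
$h_n\in H$ and $t_n\in T$. Indeed, the jumps of $(h_n)$ then lie in the finite set
$H\cap\varphi(T)S_0T^{-1}$. In case (1), let $T$ be a transversal.

In case (2), an eigenvalue $\zeta$ of modulus one would give a nonzero
homomorphism $\chi:\Gamma\to\C$ with $\chi\circ\varphi=\zeta\chi$. Let
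$C=\max_{S_0}|\chi|$. The inequality
$\limsup_{n\to\infty}|\chi(g_n)|/n\le C$ holds for $S_0$-chains, and hence for
all chains. Choose $s$ with $|\chi(s)|>2C$. A chain with $g_0=1$ and jumps
$s^{\pm1}$ has
\[ \zeta^{-n}\chi(g_n)=\sum_{j=1}^n\pm\zeta^{-j}\chi(s). \]
Choose the signs to make all the real parts nonnegative, or to make all the
imaginary parts nonnegative. For one of these two choices the upper limit is at
least $|\chi(s)|/2$, a contradiction.

Now let $(g_n)$ be an $S_0$-chain that is close to a chain in $H$. Its image
$(v_n)$ in $\Z^d$ is bounded, and $v_{n+1}-Av_n$ lies in the image of $S_0$.
Since $A$ has no eigenvalue of modulus one, the $v_n$ lie in a finite set that
does not depend on the chain. Let $T$ be a lift of this set.
\end{proof}

\subsection{Twisted conjugacy}
For an automorphism $\psi$, let $R(\psi)$ be the number of classes of the
equivalence relation $\gamma\sim\psi(\delta)^{-1}\gamma\delta$.

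\begin{lemma}\label{reidemeister}
For all $n\ge1$, we have $R(\varphi^n)\le|B_0|\,|S_0|^n$.
\end{lemma}

\begin{proof}
Given $\gamma$, let $(g_j)$ be the chain with $g_0=1$ whose jump $s_j$ is
$\gamma$ for $j\equiv-1\pmod n$ and is $1$ otherwise. Then
$g_{j+n}=\varphi^j(\gamma)g_j$. Let $(g_j')$ be an $S_0$-chain close to it. The
$S_0$-chains $(g'_{j+n})$ and $(\varphi^j(\gamma)g_j')$ are close, so
$g_n'=\gamma g_0'b$ with $b\in B_0$. Also $g_n'=\varphi^n(g_0')w$, where
$w\in\varphi^{n-1}(S_0)\cdots\varphi(S_0)S_0$. Hence
$\varphi^n(g_0')^{-1}\gamma g_0'=wb^{-1}$.
\end{proof}

\begin{lemma}\label{unipotent}
Let $\rho:\Gamma\to GL(V)$ be a finite-dimensional complex representation.
Suppose that $\rho(\varphi(\gamma))=A\rho(\gamma)A^{-1}$ for some $A\in GL(V)$
and all $\gamma$. Then some subgroup of finite index in $\Gamma$ has unipotent
image.
\end{lemma}

\begin{proof}
Let $U$ be the Zariski closure of $\rho(\Gamma)$, and let $L$ be that of the
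group generated by $U$ and $A$. Choose $n\ge1$ with $A^n$ in the identity
component $L^0$. The characteristic polynomial of $A^{-n}\rho(\gamma)$ depends
only on the class of $\gamma$ for $\varphi^n$. By Lemma \ref{reidemeister} it
takes finitely many values. So the characteristic polynomial of $A^{-n}u$ is
constant for $u\in U^0$.

Replace $V$ by its semisimplification as an $L^0$-module. The image $\bar L$ of
$L^0$ is now reductive, and the image $\bar U$ of $U^0$ is a connected normal
subgroup. Thus $\bar U$ is reductive, and $\bar L$ is the product of $\bar U$ and
its centralizer. Write the image of $A^{-n}$ as $zu_0$, with $u_0\in\bar U$ and
$z$ in the centralizer. The eigenvalues of $zu$ are then constant as $u$ ranges
over a maximal torus of $\bar U$. Since $z$ preserves the weight spaces, each
weight takes finitely many values and is therefore trivial. So the torus is
trivial, $\bar U$ is trivial, and $U^0$ is unipotent.
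\end{proof}

\subsection{Growth on invariant subgroups}
Let $H$ be a $\varphi$-invariant subgroup with a finite symmetric generating set
$T$, and put $M_k=\max_{t\in T}|\varphi^{-k}(t)|_T$. This sequence is
submultiplicative. The \emph{growth rate} of $\varphi^{-1}$ on $H$ is
$\lim_kM_k^{1/k}=\inf_kM_k^{1/k}$.

\begin{lemma}\label{growth}
There is $a>1$ such that the growth rate of $\varphi^{-1}$ is at least $a$ on
every infinite, finitely generated, $\varphi$-invariant subgroup $H$ of $\Gamma$.
\end{lemma}

\begin{proof}
For each finite $B$ there is $N(B)\ge1$ with the following property: two
$S_0$-chains that are $B$-close at all times $\ge m$ are $B_0$-close at all times
$\ge m+N(B)$. Otherwise we could shift and translate a sequence of
counterexamples and pass to a pointwise limit. This would give two close
$S_0$-chains that are not $B_0$-close. Let $N=N(B_0B_0)$ and $a=2^{1/N}$.

Suppose that the growth rate on $H$ is less than $a$, and fix $k$ with
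$N\log_2M_k<k$. Let $\gamma\ne1$ be in $H$, and let $P_0$ be a shortest path from
$1$ to $\gamma$ in the Cayley graph of $H$. We obtain $P_{j+1}$ from $P_j$ by
replacing each edge $(u,u')$ with a path of length at most $M_k$ from
$\varphi^{-k}(u)$ to $\varphi^{-k}(u')$. The \emph{parent} of the last vertex of
this path is $u'$, and the parent of each of its other vertices is $u$. The path
$P_j$ has length at most $|\gamma|_TM_k^j$, and consecutive vertices have equal
or consecutive parents.

For each vertex $v$ of $P_j$ we define a chain $g^v$. For $0\le i\le j$, let
$g^v_{-ik}$ be the ancestor of $v$ on $P_i$. For $n>0$ let $g_n^v=1$. Determine
the other terms by requiring that $g^v_{n+1}=\varphi(g^v_n)$ for all $n<0$,
except when $n+1=-ik$ with $0\le i<j$. The jumps lie in a finite set that does
not depend on $j$ or $v$. Consecutive vertices give chains that are $B$-close at
all times $\ge-jk$, where $B=\bigcup_{0\le i<k}\varphi^i(T\cup\{1\})$. The first
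vertex gives the constant chain $1$. The last gives the chain that equals
$\varphi^n(\gamma)$ for $n\le0$ and $1$ for $n>0$. Neither of these two depends
on $j$.

Replace each $g^v$ by a close $S_0$-chain, making the same choices at the two
ends for all $j$. We get a list of at most $|\gamma|_TM_k^j+1$ chains in which
neighbors are $B_0$-close at all times $\ge-jk+N_1$, where $N_1$ does not depend
on $j$. If we delete every second chain, keeping both ends, then neighbors in the
new list are $B_0$-close from a time $N$ units later. Repeating this, we find
that the two end chains are $B_0$-close at all times
\[ n\ge-jk+N_1+N\lceil\log_2(|\gamma|_TM_k^j)\rceil. \]
The right side tends to $-\infty$ as $j\to\infty$. Therefore
$\{\varphi^n(\gamma):n\le0\}$ is finite, and $\gamma$ is periodic. Then
$(\varphi^n(\gamma))$ is an $S_0$-chain close to the constant chain, so
$\gamma\in B_0$. Thus $H$ is finite.
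\end{proof}

\section{Length functions and nilpotent groups}\label{lengths}

We keep the hypotheses of Section \ref{shadowing}, and we now assume that
$\Gamma$ has a finite symmetric generating set $T$.

\subsection{The Lie group of a length function}
A \emph{length function} is a symmetric subadditive function
$\ell:\Gamma\to[0,\infty)$ with $\ell(1)=0$. It has \emph{ratio} $\lambda>1$ if
it is not identically zero and $\ell\circ\varphi^{-1}=\lambda\ell$. The next
lemma uses the averaging device of Patterson \cite{patterson}.

\begin{lemma}\label{existence}
If $\varphi^{-1}$ has growth rate $\lambda>1$ on $\Gamma$, then there is a length
function of ratio $\lambda$.
\end{lemma}

\begin{proof}
For $\tau>\lambda$ put $Z(\tau)=\sum_{n\ge0}\tau^{-n}M_n$ and
\[ \ell_\tau(\gamma)=\frac1{Z(\tau)}\sum_{n\ge0}\tau^{-n}|\varphi^{-n}(\gamma)|_T. \]
These are length functions, and they satisfy $\ell_\tau(\gamma)\le|\gamma|_T$,
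$\sum_{t\in T}\ell_\tau(t)\ge1$ and
$\ell_\tau(\varphi^{-1}(\gamma))=\tau(\ell_\tau(\gamma)-|\gamma|_T/Z(\tau))$.
Since $M_n\ge\lambda^n$, we have $Z(\tau)\to\infty$ as $\tau$ decreases to
$\lambda$. Take a pointwise limit along a subsequence.
\end{proof}

Let $\ell$ have ratio $\lambda$. Let $(X,d)$ be the complete metric space
obtained from the pseudometric $\ell(\gamma^{-1}\gamma')$ on $\Gamma$, and let
$x_0$ be the image of $1$. The group $\Gamma$ acts on $X$ by isometries, and the
orbit of $x_0$ is dense. The automorphism $\varphi$ induces a similarity $\Phi$
of $X$ with factor $\lambda^{-1}$. It fixes $x_0$ and satisfies
$\Phi\gamma=\varphi(\gamma)\Phi$. Let $G$ be the closure of the image of $\Gamma$
in the isometry group of $X$.

\begin{lemma}\label{doubling}
Closed balls in $X$ are compact, and $X$ has finite dimension.
\end{lemma}

\begin{proof}
Let $0<\epsilon\le1$, and let $k$ be the least integer with
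$\lambda^{-k}\le\epsilon/8$. Suppose that $\gamma_1,\dots,\gamma_J$ have
$\ell(\gamma_i)\le1$ and mutual distances greater than $\epsilon$. For
$w\in\{1,\dots,J\}^m$ put
\[ x_w=\gamma_{w_0}\,\varphi^k(\gamma_{w_1})\cdots
\varphi^{(m-1)k}(\gamma_{w_{m-1}}). \]
If $w$ and $w'$ first differ at place $j$, then
$\ell(x_w^{-1}x_{w'})\ge\lambda^{-jk}(\epsilon-4\lambda^{-k})>0$. So the $J^m$
elements $x_w$ are distinct.

Let $(g_n)$ be the chain with $g_0=1$, with jumps $s_{-1-jk}=\gamma_{w_j}^{-1}$
for $0\le j<m$, and with all other jumps equal to $1$. Then
$x_w=\varphi^{mk}(g_{-mk})$. This chain is $B$-close to an $S_0$-chain $(g_n')$,
where $B$ depends on the $\gamma_i$ but not on $m$ or $w$. The element
$g'_{-mk}$ is determined by $g_0'\in B$ and by $mk$ jumps in $S_0$. Hence
$J^m\le|B|^2|S_0|^{mk}$. Letting $m\to\infty$ gives
\[ J\le|S_0|^k. \]

Thus the unit ball is totally bounded and has finite upper box dimension.
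Applying powers of $\Phi^{-1}$ gives the same for all balls.
\end{proof}

We will use the following consequence of the work of Montgomery and Zippin
\cite{montgomery-zippin}, in the form stated in \cite{gromov81}. \emph{If a
finite-dimensional, locally compact, connected and locally connected metric space
has a transitive isometry group, then this group is a Lie group with finitely
many components.}

\begin{proposition}\label{lie}
The group $G$ is a Lie group with finitely many components. Its identity
component $G^0$ is a nontrivial simply connected nilpotent group that acts simply
transitively on $X$. Moreover, $\Gamma$ has a characteristic subgroup $\Gamma'$
of finite index such that $\varphi$ has an eigenvalue of modulus at most
$\lambda^{-1}$ on $H_1(\Gamma';\R)$.
\end{proposition}

\begin{proof}
By Lemma \ref{doubling}, $G$ acts properly on $X$. Its orbits are closed and one
of them is dense, so it is transitive.

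Call a pair $(\gamma x_0,\gamma\varphi^j(t)x_0)$ with $t\in T$ an edge of level
$j$. Its ends are at distance $O(\lambda^{-j})$, and they are joined by a
sequence of at most $M_1$ edges of level $j+1$. Repeated subdivision converges to
a continuous path. So every point of $\Gamma x_0$ is joined to $x_0$ by a path.

Let $D$ be the closed unit ball about $x_0$. It is covered by the balls
$\gamma\Phi(D)$ with $\gamma$ in some finite set. Hence each $x\in D$ is a limit
of points $\gamma_1\varphi(\gamma_2)\cdots\varphi^{j-1}(\gamma_j)x_0$, with all
$\gamma_i$ in this set. Concatenating rescaled copies of finitely many paths, we
join $x_0$ to $x$ within a ball whose radius does not depend on $x$. Using $\Phi$
and $G$, we see that $X$ is connected and locally connected.

By the theorem quoted above, $G$ is a Lie group. Since $X$ is connected, $G^0$ is
transitive. Since the stabilizer of $x_0$ is compact, $G/G^0$ is finite.

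Conjugation by $\Phi$ is an automorphism $\sigma$ of $G$ that is compatible with
$\varphi$. Apply Lemma \ref{unipotent} to the complexified adjoint
representation, with $A=d\sigma$. The closure of the image of a subgroup of
finite index contains $G^0$, so $\Ad(G^0)$ is unipotent and $G^0$ is nilpotent.
The stabilizer of $x_0$ in $G^0$ has compact unipotent image under $\Ad$, so it
is central. It therefore fixes every point of $X$, and it is trivial. The orbit
map $G^0\to X$ conjugates $\sigma$ to the contraction $\Phi$, so $G^0$ is simply
connected. It is nontrivial because $\ell\ne0$.

Let $q$ be the projection of $G^0$ onto the nonzero vector space
$V=G^0/[G^0,G^0]$. If $d(x_0,gx_0)\le1/j$, then $g^jx_0\in D$, and so
$\|q(g)\|\le C/j$ for a constant $C$. It follows that
$\|q(\sigma^ng)\|=O(\lambda^{-n})$ for every $g\in G^0$. So the eigenvalues of
$\sigma$ on $V$ have modulus at most $\lambda^{-1}$. Let $\Gamma'$ be a
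characteristic subgroup of finite index that maps into $G^0$. Its image spans
$V$, so $V$ is an equivariant quotient of $H_1(\Gamma';\R)$.
\end{proof}

\subsection{Finite generation of the kernel}
Let $\Sigma$ be the set of nonzero homomorphisms $\chi:\Gamma\to\R$ for which
$\{\chi\ge0\}$ spans a connected subgraph of the Cayley graph. We use two
theorems of Bieri, Neumann and Strebel (\cite{bns}; see \cite{strebel} for this
formulation). \emph{The set $\Sigma$ is open and does not depend on the
generating set. If $\Sigma$ contains every nonzero homomorphism, then
$[\Gamma,\Gamma]$ is finitely generated.}

\begin{proposition}\label{kernel}
The kernel of the map $\Gamma\to H_1(\Gamma;\R)$ is finitely generated.
\end{proposition}

\begin{proof}
Let $A$ be the map induced by $\varphi$ on $H_1(\Gamma;\R)$. By Lemma
\ref{heredity}, this space is the sum of the stable and unstable subspaces $V^s$
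and $V^u$. We will show that every nonzero $\chi$ that vanishes on $V^u$ lies in
$\Sigma$. Replacing $\varphi$ by $\varphi^{-1}$ gives the same for those that
vanish on $V^s$. For any other $\chi$, positive multiples of the $\chi\circ A^n$
accumulate at a nonzero homomorphism that vanishes on $V^s$. Since $\Sigma$ is an
open $\varphi$-invariant cone, it then contains $\chi$, and the proposition
follows.

So let $\chi\ne0$ vanish on $V^u$, and let $\pi:\Gamma\to V^s$ be the projection.
Choose a norm on $V^s$ and a number $\lambda>1$ with $\lambda\|A|_{V^s}\|<1$.
The function
\[ |v|_*=\sum_{n\in\Z}\lambda^n\min\{1,\|A^nv\|\} \]
defines a translation-invariant metric on $V^s$. This metric gives the usual
topology and the usual bounded sets, and $|A^{-1}v|_*=\lambda|v|_*$.

Let $m(\gamma)$ be the infimum, over all edge paths from $1$ to $\gamma$, of the
diameter in this metric of the image of the vertices under $\pi$. Then $m$ is a
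length function with $m\ge|\pi|_*$. Applying $\varphi^{\pm1}$ to a path and
joining consecutive images by paths of bounded length gives
\[ m(\varphi^{\pm1}(\gamma))\le\lambda^{\mp1}m(\gamma)+C. \]
Hence $\ell(\gamma)=\lim_n\lambda^{-n}m(\varphi^{-n}(\gamma))$ exists, and
$\ell-m$ is bounded. This $\ell$ is a length function of ratio $\lambda$ with
$\ell\ge|\pi|_*$.

Form $X$ and $G$ from $\ell$. The homomorphism $\chi$ extends to a uniformly
continuous function $\hat\chi$ on $X$, and by continuity
$\hat\chi(gx)=\hat\chi(gx_0)+\hat\chi(x)$ for $g\in G$. Suppose that
$\chi(\gamma)\ge0$. By Proposition \ref{lie}, $\gamma x_0=\exp(Y)x_0$ for some
$Y$ in the Lie algebra of $G^0$. Along the path $\exp(tY)x_0$, $0\le t\le1$, we
have $\hat\chi=t\chi(\gamma)\ge0$.

Choose elements $1=g_0,\dots,g_j=\gamma$ of $\Gamma$ such that each $g_ix_0$ is
within distance $1$ of this path and $\ell(g_{i-1}^{-1}g_i)\le3$. The numbers
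$m(g_{i-1}^{-1}g_i)$ are then uniformly bounded. So $1$ is joined to $\gamma$ by
an edge path on which $\chi\ge-C'$, where $C'$ does not depend on $\gamma$.

Finally, choose $t\in T$ with $\chi(t)>0$ and $k$ with $k\chi(t)\ge C'$. Take the
path just constructed for $t^{-k}\gamma t^k$ and translate it by $t^k$. It joins
$t^k$ to $\gamma t^k$ within $\{\chi\ge0\}$. Edges labeled $t$ join $1$ to $t^k$
and $\gamma$ to $\gamma t^k$ within the same set. Thus $\chi\in\Sigma$.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{virtually-nilpotent}
The group $\Gamma$ is virtually nilpotent, and $\varphi_*$ has no eigenvalue of
modulus one.
\end{proposition}

\begin{proof}
We construct finitely generated characteristic subgroups
$\Gamma=H_0>H_1>\cdots$ on each of which $\varphi$ is expansive and has the
shadowing property. Let $a$ be the constant of Lemma \ref{growth} for $\Gamma$.

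Suppose that $H_i$ is infinite. By Lemmas \ref{growth} and \ref{existence}, it has
a length function of ratio at least $a$. Let $H_i'$ be the subgroup of finite
index given by Proposition \ref{lie}, and let $H_{i+1}$ be the kernel of
$H_i'\to H_1(H_i';\R)$. By Lemma \ref{heredity} and Proposition \ref{kernel},
$H_{i+1}$ has the required properties. The automorphism $A_i$ of the free abelian
group $H_i'/H_{i+1}$ has no eigenvalue of modulus one, and it has an eigenvalue
of modulus at most $a^{-1}$. Since $\det A_i=\pm1$, the product of the moduli of
its expanding eigenvalues is at least $a$.

Suppose that the construction reaches $H_r$, and let $P=\Gamma/H_r$. Apply Lemma
\ref{unipotent} to the action of $\Gamma$ by conjugation on each
$(H_i'/H_{i+1})\otimes\C$. We find that a subgroup of finite index in $P$ acts
unipotently on these factors and trivially on the finite factors $H_i/H_i'$. This
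subgroup is nilpotent. Let $P'$ be a characteristic torsion-free nilpotent
subgroup of finite index in $P$. The eigenvalues of $\varphi_*$ on its Lie
algebra are those of $A_0,\dots,A_{r-1}$.

For a finitely generated torsion-free nilpotent group, one has the standard
formula $R(\psi)=|\det(1-\psi_*)|$ whenever the determinant is nonzero. (It is
clear for $\Z^d$, and both sides are multiplicative along the upper central
series.) Each twisted conjugacy class of $P$ meets at most $[P:P']$ classes of
$P'$. By Lemma \ref{reidemeister},
\[ \prod_{i<r}|\det(1-A_i^n)|=R(\varphi^n|_{P'})\le[P:P']\,|B_0|\,|S_0|^n. \]
Taking $n$th roots and letting $n\to\infty$ gives $a^r\le|S_0|$.

So the construction stops, which means that some $H_r$ is finite. The argument
given for $P$ now applies to $\Gamma$ itself, with one more finite factor.
\end{proof}

\section{Proofs of main theorems}\label{summary}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
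If there is a nontrivial trapped continuum, then Lemmas \ref{index} and
\ref{nonproper} give the last two assertions. Suppose that there is none. We must
show that $f$ is algebraic.

By Proposition \ref{global}, $\varphi$ has the shadowing property and $\tM$ is
contractible. In particular $\Gamma$ is torsion-free. By Proposition
\ref{virtually-nilpotent} and Section \ref{nilpotent}, $\Gamma$ is the
fundamental group of an infranilmanifold $\Gamma\backslash N$, and $\varphi$ is
induced by a hyperbolic affine map $\alpha$ of $N$.

Let $e$ be the identity of $N$. Given $p\in\tM$, choose $g_n$ with
$d(\tf^np,g_no)\le\diam M$. Then $(g_ne)$ is an $r$-pseudo-orbit of $\alpha$,
with $r$ independent of $p$. By Lemma \ref{affine} it stays within a uniform
distance $C$ of the orbit of a unique point $\Theta(p)$.

By Proposition \ref{global} and Lemma \ref{affine}, both $\tM$ and $N$ are
identified in this way with the set of chains modulo closeness. So $\Theta$ is a
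bijection. Translating chains shows that $\Theta$ is $\Gamma$-equivariant, and
shifting them shows that $\Theta\tf=\alpha\Theta$.

To prove continuity, let $p_j\to p$. Every subsequence has a further subsequence
along which the chosen chains converge pointwise to a chain $(g_n)$ and
$\Theta(p_j)$ converges to a point $y$. Then $d(\tf^np,g_no)\le\diam M$, and the
orbit of $y$ stays within $C$ of $(g_ne)$. So $y=\Theta(p)$. Thus $\Theta$
descends to a continuous bijection $M\to\Gamma\backslash N$. This is a
homeomorphism that conjugates $f$ to the map induced by $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{hyp-exp} and Theorem \ref{dichotomy}, each of \eqref{htpy} and
\eqref{proper} implies \eqref{alg}.

Suppose that $f$ is algebraic. By Lemma \ref{nil-hyp}, $\varphi$ is hyperbolic.
Two fixed points of the same lift of $f^n$ have $\tf$-orbits at bounded distance,
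so they coincide by Lemma \ref{affine}. Hence $I_n(f)\le1$, and \eqref{htpy}
holds. By Lemma \ref{index} there is then no nontrivial trapped continuum, so
\eqref{proper} follows from Proposition \ref{global}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{obstruction}]
Let $f$ be an Anosov diffeomorphism that is homotopy conjugate to $g$. For a
suitable lift of $f$, the two induced automorphisms are conjugate by an
isomorphism of the fundamental groups. Also $I_n(f)=I_n(g)$ for all $n$
(\cite{jiang}). By Theorem \ref{dichotomy}, $f$ is algebraic. So the fundamental
group is virtually nilpotent, a contradiction.

It remains to check the hypotheses for the products in the statement. Their
fundamental groups contain hyperbolic surface groups. Each factor induces an
expansive automorphism, by Example \ref{pA} or by Lemmas \ref{hyp-exp} and
\ref{nil-hyp}, and hence so does the product. The index of a fixed point class of
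a homeomorphism of a closed hyperbolic surface is bounded in terms of the Euler
characteristic (\cite{jiang-guo}), and $I_n\le1$ for an algebraic factor. The
fixed point classes of a product are the products of the classes of the factors,
and their indices multiply. So the numbers $I_n(g)$ are bounded.
\end{proof}

\begin{thebibliography}{BNS87}

\bibitem[BF92]{bestvina-feighn} M.~Bestvina and M.~Feighn, \emph{A combination
theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992),
85--101.

\bibitem[BNS87]{bns} R.~Bieri, W.~D. Neumann and R.~Strebel, \emph{A geometric
invariant of discrete groups}, Invent. Math. \textbf{90} (1987), 451--477.

\bibitem[Bri77]{brin} M.~Brin, \emph{Nonwandering points of Anosov
diffeomorphisms}, Ast\'erisque \textbf{49} (1977), 11--18.

\bibitem[BM81]{brin-manning} M.~Brin and A.~Manning, \emph{Anosov diffeomorphisms
with pinched spectrum}, Lecture Notes in Math. \textbf{898}, Springer, 1981,
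48--53.

\bibitem[Der21]{dere} J.~Der\'e, \emph{Strongly scale-invariant virtually
polycyclic groups}, arXiv:2103.05938.

\bibitem[FN15]{felshtyn} A.~Fel'shtyn and T.~Nasybullov, \emph{The $R_\infty$ and
$S_\infty$ properties for linear algebraic groups}, arXiv:1506.02464.

\bibitem[Fra69]{franks69} J.~Franks, \emph{Anosov diffeomorphisms on tori},
Trans. Amer. Math. Soc. \textbf{145} (1969), 117--124.

\bibitem[Fra70]{franks70} J.~Franks, \emph{Anosov diffeomorphisms}, Global
Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970, 61--93.

\bibitem[GL15]{gogolev-lafont} A.~Gogolev and J.-F. Lafont, \emph{Aspherical
products which do not support Anosov diffeomorphisms}, arXiv:1511.00261.

\bibitem[Gro81]{gromov81} M.~Gromov, \emph{Groups of polynomial growth and
expanding maps}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{53} (1981),
53--78.

\bibitem[Gro87]{gromov87} M.~Gromov, \emph{Hyperbolic groups}, Essays in Group
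Theory, Springer, 1987, 75--263.

\bibitem[Gui73]{guivarch} Y.~Guivarc'h, \emph{Croissance polynomiale et
p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France \textbf{101}
(1973), 333--379.

\bibitem[Ham12]{hammerlindl} A.~Hammerlindl, \emph{Polynomial global product
structure}, arXiv:1203.5319.

\bibitem[Han85]{handel} M.~Handel, \emph{Global shadowing of pseudo-Anosov
homeomorphisms}, Ergodic Theory Dynam. Systems \textbf{5} (1985), 373--377.

\bibitem[Jia83]{jiang} B.~Jiang, \emph{Lectures on Nielsen Fixed Point Theory},
Contemp. Math. \textbf{14}, Amer. Math. Soc., 1983.

\bibitem[JG93]{jiang-guo} B.~Jiang and J.~Guo, \emph{Fixed points of surface
diffeomorphisms}, Pacific J. Math. \textbf{160} (1993), 67--89.

\bibitem[KH95]{katok-hasselblatt} A.~Katok and B.~Hasselblatt, \emph{Introduction
to the Modern Theory of Dynamical Systems}, Cambridge Univ. Press, 1995.

\bibitem[LR85]{lee-raymond} K.~B. Lee and F.~Raymond, \emph{Rigidity of almost
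crystallographic groups}, Contemp. Math. \textbf{44} (1985), 73--78.

\bibitem[Man74]{manning} A.~Manning, \emph{There are no new Anosov
diffeomorphisms on tori}, Amer. J. Math. \textbf{96} (1974), 422--429.

\bibitem[MZ55]{montgomery-zippin} D.~Montgomery and L.~Zippin, \emph{Topological
Transformation Groups}, Interscience, 1955.

\bibitem[Nek12]{nekrashevych} V.~Nekrashevych, \emph{Locally connected Smale
spaces, pinched spectrum, and infra-nilmanifolds}, arXiv:1210.7383.

\bibitem[Pat76]{patterson} S.~J. Patterson, \emph{The limit set of a Fuchsian
group}, Acta Math. \textbf{136} (1976), 241--273.

\bibitem[Pay09]{payne} T.~L. Payne, \emph{Anosov automorphisms of nilpotent Lie
algebras}, J. Mod. Dyn. \textbf{3} (2009), 121--158.

\bibitem[Sma67]{smale} S.~Smale, \emph{Differentiable dynamical systems}, Bull.
Amer. Math. Soc. \textbf{73} (1967), 747--817.

\bibitem[Str12]{strebel} R.~Strebel, \emph{Notes on the Sigma invariants},
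arXiv:1204.0214.

\bibitem[Thu98]{thurston} W.~P. Thurston, \emph{Hyperbolic structures on
3-manifolds, II: Surface groups and 3-manifolds which fiber over the circle},
arXiv:math/9801045.

\bibitem[Zha22]{zhang} D.~Zhang, \emph{Anosov diffeomorphisms on a product of
surfaces}, arXiv:2205.11296.

\end{thebibliography}

\end{document}
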